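\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\title{Vortex sheets as large time limits of vortex patches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct solutions of 2D incompressible Euler with bounded, compactly supported vorticity which, after rescaling by $\sqrt t$ and rotating, converge as $t\to\infty$ to a measure containing a vortex sheet. Thus at the critical scale for the spreading of net vorticity, the large time limit need not be a system of point vortices. The sheet comes from a single vortex patch. In spite of the Kelvin--Helmholtz instability, this patch is stretched for all time, to length $\sqrt t$ and width $1/\sqrt t$, and its velocity field tends to zero uniformly.
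\end{abstract}

\section{Introduction}
This paper concerns the Euler equation in the plane. With time normalized as in \cite{Zbarsky}, its vorticity form is
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=x^\perp/|x|^2.
\end{equation}
Bounded, compactly supported data give a unique global solution \cite{Yudovich}. We ask what such a solution looks like from far away after a long time.

If $\omega$ has one sign, it looks like a single point vortex. The radius of the support is $O(t^{1/3})$ by Marchioro \cite{Marchioro} and $O((t\log t)^{1/4})$ by Iftimie--Sideris--Gamblin \cite{ISG}; see \cite{CFW} for a recent improvement. If $\omega$ changes sign, the support can grow linearly \cite{ISG}, but the fast-moving pieces are nearly neutral. Indeed, Iftimie--Lopes Filho--Nussenzveig Lopes \cite{ILL} proved that
\[
t^{2a}\omega(t^ax,t)\rightharpoonup\Big(\int\omega\Big)\delta_0\qquad\text{as }t\to\infty,\text{ for every }a>1/2.
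\]
The exponent $a=1/2$ is the one for which the rescaling is a symmetry of \eqref{euler}, and Zbarsky \cite{Zbarsky} showed that the conclusion fails there. After earlier work of Iftimie--Marchioro \cite{IM} on a model problem, he proved that three patches of radius at most $t^{1/4+\epsilon}$ can follow a self-similarly expanding triple of point vortices forever. D\'avila--del Pino--Musso--Parmeshwar \cite{DDMP} later found solutions of this kind whose three pieces stay bounded in size.

The question that remains is which limits can occur at $a=1/2$. In all the examples known to us, the limit is a sum of Dirac masses, up to a rotation. There is a reason to expect this in general. At time $t$ the different pieces strain one another at the rate $1/t$, while a piece of bounded size turns at a rate of order one and is hardly deformed.

We show that this expectation is false: the limit can contain a vortex sheet (see Theorem~\ref{main} for the precise statement). Our solutions consist of several small vortices, whose initial shapes are arbitrary, together with one long patch. That patch turns so slowly that a strain of size $1/t$ keeps stretching it. It converges weakly to zero however one translates it, and the velocity it generates decays like $t^{-1/2}$. Its enstrophy moves to arbitrarily small scales, while its velocity field keeps a fixed amount of kinetic energy at the scale $\sqrt t$. Loss of compactness is central to the conjectures on long time behavior surveyed in \cite{DE}. In inviscid damping results such as \cite{IJ} it is produced by a persistent shear, and the vorticity stays in a bounded region. Here there is no persistent shear, and the patch disperses in space.

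We next recall what is known about thin patches. In a uniform strain an elliptical patch remains elliptical and can be elongated indefinitely, as shown by Kida \cite{Kida}. Thin ellipses are very unstable, however \cite{Love,Dritschel}, and in our setting the strain is not uniform along the patch, so the unstable modes are forced at all times. Vortex sheets themselves are locally well posed for analytic data \cite{SSBF}, and Duchon--Robert \cite{DR} constructed global sheets near the flat one. Self-similar systems of sheets and point vortices were found numerically by O'Neil \cite{ONeil}. Unsteady sheets have been obtained as limits of thin layers of vorticity by Benedetto--Pulvirenti \cite{BP}, Caflisch--Lombardo--Sammartino \cite{CLS} and Enciso--Fern\'andez--Meyer \cite{EFM}. These last three results concern a bounded time interval and a family of layers. We need a single layer to follow a sheet forever, while its aspect ratio, and with it the number of unstable modes, grows like $t$.

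The proof rests on three observations. First, if one writes the patch as a conformal image of an ellipse, its equation of motion extends regularly to zero thickness, even at the two tips. At zero thickness, the linearized equation has an exponential dichotomy in the time $\log t$, and we solve it in norms of the type used in \cite{DR}. Second, the dichotomy is lost only at wavelengths comparable to the thickness, that is, at frequencies of order $t$. We do not solve the true equation at these frequencies. By analyticity, this leaves an error $e^{-\Lambda t}$. Third, errors can be amplified at most like $e^{C\ell t}$, where $\ell$ is a multiple of the vorticity of the patch. By making the sheet short compared with its distance to the other vortices, we can make $\Lambda/\ell$ as large as we like. An exact solution is then found by solving backward in time. The small vortices are confined by a version of the moment renormalization of \cite{Zbarsky}.

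\section{Systems of point vortices and sheets}\label{sec:systems}
We identify $\R^2$ with $\C$. For a compactly supported measure $\m$, write
\[
F_\m(y)=\int\frac{d\m(y')}{y-y'},\qquad\text{so that}\qquad K*\m=i\ol{F_\m}.
\]
Given a rotation rate $\beta\in\R$, we set
\[
\kappa=\tfrac12+i\beta,\qquad c=i\bar\kappa=\beta+\tfrac i2,\qquad x=t^\kappa y,\qquad\tau=\log t .
\]
Throughout, $t$ and $\tau$ are related in this way. The rescaled vorticity is $\tilde\omega(y,\tau)=t\,\omega(t^\kappa y,t)$, and fluid particles move according to
\begin{equation}\label{simflow}
\frac{dy}{d\tau}=i\ol{F_{\tilde\omega}(y)}-\kappa y=i\,\ol{\big(F_{\tilde\omega}(y)-c\bar y\big)}.
\end{equation}

By a \emph{sheet} we mean a nonzero real multiple of the image under $Z$ of the measure $|Z'(w)|^2\sqrt{4-w^2}\,dw$ on $[-2,2]$, where $Z$ is holomorphic and injective near $[-2,2]$. A sheet lives on an analytic arc, and its density vanishes only at the two ends. An \emph{expanding configuration} is a finite sum $\m$ of point masses $\Gamma_j\delta_{y_j}$ and sheets, with disjoint supports, such that
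\begin{equation}\label{selfsim}
F_\m(y)=c\bar y\qquad\text{on }\supp\m.
\end{equation}
Here a point mass does not act on itself, and on a sheet we take the mean of the two boundary values. Equation \eqref{selfsim} says that the image of $\m$ under $y\mapsto t^\kappa y$ solves the point vortex and Birkhoff--Rott equations.

Now suppose that $\m$ consists of $n_0$ point vortices only. We call it \emph{nondegenerate} if the map
\[
\mathcal P:\big((y_j),(\Gamma_j),\beta\big)\mapsto\Big(\sum_{k\ne j}\frac{\Gamma_k}{y_j-y_k}-c\bar y_j\Big)_{j}\in\C^{n_0}
\]
has surjective differential there. A \emph{saddle} of $\m$ is a point $y_0\notin\supp\m$ with
\[
F_\m(y_0)=c\bar y_0,\qquad|F_\m'(y_0)|>|c|,
\]
that is, a nondegenerate saddle point of \eqref{simflow}. Having a saddle is an open condition. The next lemma is proved in the appendix.

\begin{lemma}\label{configlemma}
\begin{enumerate}
\item Every expanding configuration satisfies $(\int d\m)^2=\sum_j\Gamma_j^2$, and every nonzero one contains a point vortex.
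\item Every expanding configuration of three point vortices is nondegenerate.
\item Place circulations $\frac{3}{\sqrt2}(-2,-2,1)$ at the points $-1$, $1$, $1+i\sqrt2$, and translate the center of vorticity to $0$. This is an expanding configuration, and it has a saddle.
\end{enumerate}
\end{lemma}
Up to the unit of time, the triple in part 3 is the example used in \cite{Zbarsky}.

Fix a configuration $(y_j^\circ,\Gamma_j^\circ,\beta^\circ)$ with Cauchy transform $F^\circ$, constants $\kappa^\circ,c^\circ$, and a saddle $y_0$. We will insert a short sheet at $y_0$. Its strength $\nu\in\R$ and its direction $\varphi$ are chosen so that
\begin{equation}\label{locking}
s:=e^{2i\varphi}(F^\circ)'(y_0)=c^\circ-\nu/2 .
\end{equation}
Taking moduli, this requires
\begin{equation}\label{nusign}
\nu(\nu-4\beta^\circ)=4\big(|(F^\circ)'(y_0)|^2-|c^\circ|^2\big)>0 .
\end{equation}
So there is one positive and one negative choice of $\nu$. We fix either of them, together with a corresponding $\varphi$.

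\section{Result statement and preliminaries}
\begin{theorem}\label{main}
Take a nondegenerate expanding configuration of $n_0$ point vortices with a saddle $y_0$, and let $\nu,\varphi$ satisfy \eqref{locking}. There is $\mu>0$ such that for every sufficiently small $\eta>0$ the following holds, with $\gamma=\nu\eta^2$.

There is an expanding configuration $\m=\gamma\sigma+\sum_j\Gamma_j\delta_{y_j}$, with rotation rate $\beta$, where $\sigma$ is a sheet of mass one. The parameters $(y_j,\Gamma_j,\beta)$ are within $O(\eta^2)$ of the given ones, and $\Sigma=\supp\sigma$ is within $O(\eta^2)$ of the segment $y_0+\eta e^{i\varphi}[-2,2]$.

Let $1/4<\theta\le1/3$, and let $\varpi$ be any number with the sign of $\nu$. For $1\le j\le n_0$, let $\omega_j^{\rm in}$ be any bounded, compactly supported function of one sign with integral $\Gamma_j$. Then for every sufficiently large $t_0$ there is a solution $\omega=\omega_0+\omega_1+\dots+\omega_{n_0}$ of \eqref{euler} on $[t_0,\infty)$, each summand being transported by $u$, such that for some constant $C_*$ and all $t\ge t_0$:
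\begin{enumerate}
\item For $j\ge1$, $\omega_j(t_0)$ is a translate of $\omega_j^{\rm in}$. The center of mass $x_j(t)$ of $\omega_j(t)$ satisfies $|x_j(t)-t^\kappa y_j|\le C_*t^{1/2-\mu}$, and $\supp\omega_j(t)\subseteq\ol B(x_j(t),t^\theta)$.
\item $\omega_0(t)$ is $\varpi$ times the indicator function of a compact set of area $\gamma/\varpi$. This set lies within $C_*t^{-1/2}$ of an analytic arc, and within $C_*t^{1/2-\mu}$ of $t^\kappa\Sigma$.
\item $\|K*\omega_0(t)\|_{L^\infty}\le C_*t^{-1/2}$.
\item For every Lipschitz function $\phi$,
\[
\Big|\int\phi(y)\,t\,\omega(t^\kappa y,t)\,dy-\int\phi\,d\m\Big|\le C_*t^{-\mu}\Lip(\phi).
\]
\end{enumerate}
\end{theorem}

We make a few comments. First, by Lemma~\ref{configlemma} the hypotheses hold for a nonempty open set of expanding triples. So four patches suffice for a limit that is not atomic. Second, parts 1, 2 and 4 show that the diameter of the thin patch is comparable to $\sqrt t$. By part 3, $\omega_0(\cdot+a(t),t)\rightharpoonup0$ in $L^2$ for every choice of $a(t)$, although $\|\omega_0\|_{L^2}$ is constant. Third, by Lemma~\ref{configlemma} the circulations obey $(\gamma+\sum\Gamma_j)^2=\sum\Gamma_j^2$, which replaces the condition $\sum_{j<k}\Gamma_j\Gamma_k=0$ of \cite{Zbarsky}. The lemma also shows that the point vortices cannot be removed from such a configuration. We do not know whether the whole velocity field of a nonzero solution can tend to zero. Finally, the initial thin patch is produced by the construction. We claim neither that it is stable nor that its boundary is smooth.

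\medskip
\textbf{Conventions.} Constants $C$ depend only on the given configuration, $y_0$ and $\nu$. Constants $C_R$ may also depend on a large parameter $R\ge3$. Constants $C_*$ may depend on all the parameters except $t_0$ and a final time $T$. We first fix $\mu\in(0,1/6)$ as in Section~\ref{sec:coupling}, and two small numbers $r,\varepsilon$ as in Section~\ref{sec:trunc}. We then choose $R$ large by \eqref{chooseR}, then $\eta$ small depending on $R$, and lastly $t_0$ large. Until the last step we work on $[t_0,T]$, or equivalently on $[\tau_0,\tau_1]$, and all estimates are uniform in $T$.

We use Yudovich's theorem in the following form. Let $v$ be a bounded divergence-free field, continuous in $t$ and Lipschitz in $x$. For bounded, compactly supported data, the equation $\partial_t\omega+(K*\omega+v)\cdot\nabla\omega=0$ has a unique solution in both time directions, transported by area-preserving homeomorphisms. On bounded time intervals these homeomorphisms depend continuously on $v$ in the uniform norm, and on the data in the weak-$*$ topology, provided the Lipschitz constants, sup norms and supports stay bounded. The same holds for data of one sign if $v$ is replaced by $v-\int v\omega/\int\omega$. The Lagrangian proof in \cite[Chapter 2]{MP} applies to these variants, because the added terms are Lipschitz functions of the particle positions.

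\section{The thin patch}\label{sec:thin}
We use the local coordinate $z$ given by $y=y_0+\eta e^{i\varphi}z$. A patch of vorticity $\varpi$ and circulation $\gamma$ occupies a region $D=D(\tau)$ of the $z$-plane with area $4\pi p$, where
\[
p=\frac{\nu}{4\pi\varpi t}.
\]
If $V(y,\tau)$ is the Cauchy transform of the rest of the rescaled vorticity, \eqref{simflow} becomes
\begin{equation}\label{local}
\frac{dz}{d\tau}=i\,\ol{\big(\nu\hat F(z)+W(z,\tau)\big)}-\kappa z,\qquad\hat F(z)=\frac1{4\pi p}\int_D\frac{dA(z')}{z-z'},
\end{equation}
where
\begin{equation}\label{defW}
W(z,\tau)=\eta^{-1}e^{i\varphi}\big(V(y_0+\eta e^{i\varphi}z,\tau)-c\bar y_0\big).
\end{equation}
In this section $W$ is a given holomorphic function close to $sz$.

\subsection{The equation of motion}
For $g(\alpha)=\sum_{n\in\mathbb Z}g_ne^{in\alpha}$, let
\[
\|g\|_k=\sum_n(1+|n|)^kR^{|n|}|g_n| .
\]
These are algebra norms, and we refer to $R$ as their radius. We write $\bar g$ for the analytic extension of the conjugate of $g|_\R$, and $g'=\partial_\alpha g$.

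Let $f^\circ=2\cos\alpha$, and let $f$ be an even function with $\|f-f^\circ\|_2\le rR$, where $r$ is small. Then $f(\alpha)=Z(2\cos\alpha)$ with $Z$ holomorphic. Put
\[
Q(\alpha,\alpha')=\frac{f(\alpha)-f(\alpha')}{2\cos\alpha-2\cos\alpha'},
\]
and measure functions of two variables by the algebra norm $\|Q\|=\sum(1+|j|)R^{|j|+|l|}|Q_{jl}|$. We have
\[
\frac{\cos n\alpha-\cos n\alpha'}{\cos\alpha-\cos\alpha'}=\sum_{j,l\in\{1-n,3-n,\dots,n-1\}}e^{i(j+l)\alpha/2}\,e^{i(j-l)\alpha'/2}.
\]
The term $(j,l)$ has weight at most $nR^{\max(|j|,|l|)}$, and each value of the maximum occurs at most $4n$ times. So this function has norm at most $5n^2R^{n-1}$, and
\begin{equation}\label{Qbound}
\|Q-1\|\le3R^{-1}\|f-f^\circ\|_2\le1/2 .
\end{equation}
In particular $Z$ is injective, with $|Z'-1|\le1/2$, on the ellipses $\E_\delta=\{2\cos\alpha:|\im\alpha|\le\delta\}$ with $\delta<1$. We look for the patch in the form
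\[
D=Z(\E_\delta),\qquad\partial D=\{f(\alpha-i\delta):\alpha\in\R\}.
\]

Let $m(x)=\sinh x/x$. The area of $D$ is $4\pi\delta\sum_{n\ge1}n^2|f_n|^2m(2n\delta)$. We therefore define $\delta=ph$ by
\begin{equation}\label{defh}
h\sum_{n\ge1}n^2|f_n|^2m(2nph)=1 .
\end{equation}
For $0\le p\le r$ this determines $h\in[1/2,2]$ as a smooth function of $(f,p)$. Since $\partial_\tau p=-p$, the rate $\lambda=\partial_\tau\delta/\delta$ is
\begin{equation}\label{deflambda}
\lambda=-\frac{\sum_{n\ge1}n^2\big(|f_n|^2+2\re(\ol{f_n}\,\partial_\tau f_n)\big)m(2n\delta)}{\sum_{n\ge1}n^2|f_n|^2\cosh(2n\delta)} .
\end{equation}

Next we compute $\hat F$. Let $\sD=-i\partial_\alpha$ and
\[
G=m(2\delta\sD)\bar f'=\frac{\bar f(\cdot+2i\delta)-\bar f(\cdot-2i\delta)}{4i\delta}=:\sum_{n\ge1}G_n\sin n\alpha .
\]
For $z\notin D$ we have $\int_D\frac{dA(z')}{z-z'}=\frac1{2i}\oint\frac{\bar z'dz'}{z-z'}$. On $\partial D$ we have $z'=f(\alpha')$ and $\bar z'=\bar f(\alpha'+2i\delta)$, with $\im\alpha'=-\delta$. We move the contour to the real axis and use that $f$ is even, which gives
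\begin{equation}\label{Fhat}
\hat F(z)=\frac h{4\pi}\int_0^{2\pi}\frac{G(\alpha')f'(\alpha')}{z-f(\alpha')}\,d\alpha'.
\end{equation}
For $\im\alpha<0$ and real $\alpha'$,
\[
\frac{f'(\alpha')}{f(\alpha)-f(\alpha')}=-2\sum_{n\ge1}e^{-in\alpha}\sin n\alpha'-\partial_{\alpha'}\log Q .
\]
Hence on $\partial D$ we have
\begin{equation}\label{defH}
\hat F\circ f=H+\frac{ih}2G,\qquad H=-\frac h2\sum_{n\ge1}G_n\cos n\alpha-\frac h{4\pi}\int_0^{2\pi}G(\alpha')\,\partial_{\alpha'}\log Q\,d\alpha'.
\end{equation}
The function $H$ is even.

Let $z(\alpha,\tau)=f(\alpha-i\delta,\tau)$ for real $\alpha$, and let $v$ be the vector field in \eqref{local}. The boundary moves with the fluid exactly when
\[
N:=\im\big[(\partial_\tau z-v(z))\,\ol{\partial_\alpha z}\big]
\]
vanishes. Since $\dv v=-1$ and the area of $D$ is proportional to $e^{-\tau}$, the mean of $N$ is always zero. Set
\[
E=\partial_\tau f+\kappa f,\qquad B=(\nu H+W\circ f)f',\qquad g^-=g(\cdot-i\delta).
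\]
Then
\[
N=\im\big[E^-\ol{(f')^-}\big]-\delta\lambda|(f')^-|^2-\re B^-+\tfrac{\nu h}2\im(Gf')^- .
\]
We split $N$ by parity. Write $g^-=\sC g+\sT g$, where
\[
\sC=\cosh(\delta\sD),\qquad\sT=\sinh(\delta\sD),\qquad\sS=\sD\,m(\delta\sD),\qquad\text{so that }\sT=\delta\sS.
\]
The operator $\sC$ preserves parity and $\sT$ reverses it. With $m_1(x)=(m(x)-1)/x$, we have $\im(Gf')=2\delta\im[f'\,\sD m_1(2\delta\sD)\bar f']$ on the real axis. Therefore $N=N_o+\delta N_e$, with $N_o$ odd, $N_e$ even, and
\begin{equation}\label{NoNe}
\begin{aligned}
N_o&=\im\big[\sC E\,\ol{\sC f'}+\sT E\,\ol{\sT f'}\big]-2\delta\lambda\re\big[\sC f'\,\ol{\sT f'}\big]-\re\sC B+\tfrac{\nu h}2\im\sT(Gf'),\\
N_e&=\im\big[\sC E\,\ol{\sS f'}+\sS E\,\ol{\sC f'}\big]-\lambda\big(|\sC f'|^2+|\sT f'|^2\big)-\re\sS B\\
&\qquad+\nu h\,\sC\im\big[f'\,\sD m_1(2\delta\sD)\bar f'\big].
\end{aligned}
\end{equation}

These formulas make sense at $p=0$. There $G=\bar f'$ and $\lambda=\partial_\tau h/h-1$. By \eqref{Fhat}, $\hat F$ is then the Cauchy transform of the sheet
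\[
\sigma_f=f_*\Big(\frac{h|f'|^2}{4\pi}\,d\alpha\Big),
\]
and $H$ is the mean of its two boundary values. With $U=E-i\ol{(\nu H+W\circ f)}$, \eqref{NoNe} reduces to
\begin{equation}\label{BR}
N_o=\im(U\bar f'),\qquad N_e=\partial_\alpha\re(U\bar f')-h^{-1}\partial_\tau\big(h|f'|^2\big).
\end{equation}
Setting these to zero gives the Birkhoff--Rott equation. We write $\N(f)$ for the pair $(N_o,N_e)$, with the mean of $N_e$ removed.

\subsection{The linearized equation}
For functions of $(\alpha,\tau)$ and $0\le\mu\le1$, define
\begin{gather*}
\|g\|_{k,\mu}=\sum_n(1+|n|)^kR^{|n|}\operatorname*{ess\,sup}_{\tau_0\le\tau\le\tau_1}t^\mu|g_n(\tau)|,\\
\|g\|_{X_\mu}=\|g\|_{2,\mu}+\|\partial_\tau g\|_{1,\mu},\qquad\|(N_o,N_e)\|_{Y_\mu}=\|N_o\|_{1,\mu}+\|N_e\|_{0,\mu}.
\end{gather*}
The space $X_\mu$ consists of even complex functions. The space $Y_\mu$ consists of pairs of real functions, the first odd and the second even with mean zero. Note that $\|g\tilde g\|_{k,\mu}\le\|g\|_{k,0}\|\tilde g\|_{k,\mu}$.

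Take $p=0$, $W=sz$, $\kappa=\kappa^\circ$ and $f=f^\circ$. Then $h=1$ and $H=\cos\alpha$, so $U=0$ by \eqref{locking}. Let $L$ be the derivative of $\N$ with respect to $f$ at this point.

\begin{lemma}\label{linear}
$L$ has a linear right inverse $L^{-1}:Y_\mu\to X_\mu$ of norm at most $C/R$. On functions independent of $\tau$, $L$ is an isomorphism.
\end{lemma}
\begin{proof}
We denote variations by dots and let $\dot f=\xi+i\zeta$, with $\xi,\zeta$ real. By \eqref{defh}, $\dot h=-2\xi_1$. Define
\[
a=(h|f'|^2)^{\textstyle\cdot}+(2\xi\sin\alpha)'=-8\xi_1\sin^2\alpha+2\xi\cos\alpha-2\xi'\sin\alpha,\qquad b=2\zeta\sin\alpha .
\]
Then $a=\sum_{n\ge1}a_n\cos n\alpha$ and $b=\sum_{n\ge1}b_n\sin n\alpha$, where
\[
a_n=d_n\xi_{n-1}+2(n+2)\xi_{n+1},\qquad b_n=2\zeta_{n-1}-2\zeta_{n+1},
\]
with $d_1=2$, $d_2=4$, and $d_n=-2(n-2)$ for $n\ge3$. Lowering the index by two gains a factor $R^{-2}\le1/9$, and $2(n+2)/|d_n|\le5$. So a Neumann series inverts these relations, with
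\begin{equation}\label{xizeta}
\|\xi\|_{k+1,\mu}\le CR^{-1}\|a\|_{k,\mu},\qquad\|\zeta\|_{k,\mu}\le CR^{-1}\|b\|_{k,\mu}.
\end{equation}

An integration by parts shows that at a fixed point $z\notin[-2,2]$, the variation of $\hat F$ is $\frac1{4\pi}\int\frac{(a+ib')(\alpha')}{z-2\cos\alpha'}d\alpha'$. For $\im\alpha<0$,
\[
\frac1{4\pi}\int_0^{2\pi}\frac{\cos n\alpha'\,d\alpha'}{2\cos\alpha-2\cos\alpha'}=\frac{e^{-in\alpha}}{4i\sin\alpha}.
\]
Also, the unperturbed transform is $\hat F(2\cos\alpha)=e^{-i\alpha}$, and the even part of $\hat F'(2\cos\alpha)$ is $1/2$. Taking even parts, we get
\[
2\dot H\sin\alpha=-\tfrac12\sum(a_n+inb_n)\sin n\alpha+\dot f\sin\alpha .
\]
Since $i\ol{(\nu/2+s)}=\kappa^\circ$, it follows that
\[
2\dot U\sin\alpha=2\,\partial_\tau\dot f\sin\alpha+(i-2\beta^\circ)b+\tfrac\nu2\sum(ia_n+nb_n)\sin n\alpha .
\]
Substituting in \eqref{BR} gives
\[
\dot N_o=-\sum\big(\partial_\tau b_n+b_n+\tfrac\nu2a_n\big)\sin n\alpha,\qquad
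\dot N_e=-\sum\big(\partial_\tau a_n+(\tfrac{\nu n}2-2\beta^\circ)nb_n\big)\cos n\alpha .
\]
These are the modes of Love \cite{Love} and Dritschel \cite{Dritschel} in the thin limit.

The vector $(a_n,nb_n)$ therefore solves a forced linear ODE with matrix
\[
M_n=\begin{pmatrix}0&2\beta^\circ-\nu n/2\\-\nu n/2&-1\end{pmatrix}.
\]
Its eigenvalues $\varrho$ satisfy $\varrho(\varrho+1)=\nu n(\nu n-4\beta^\circ)/4$. By \eqref{nusign}, the right side is positive and comparable to $n^2$ for all $n\ge1$. So the eigenvalues are $\varrho_n\ge n/C$ and $-1-\varrho_n$. The spectral projections are uniformly bounded, because $M_n/n$ converges to a matrix with simple eigenvalues.

We integrate the stable component forward from $\tau_0$ and the unstable component backward from $\tau_1$, both with zero data. In the norm $\sup t^\mu|\cdot|$, each of these integrations gains a factor $1/\varrho_n$. Hence
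\[
\|a\|_{1,\mu}+\|\partial_\tau a\|_{0,\mu}+\|b\|_{2,\mu}+\|\partial_\tau b\|_{1,\mu}\le C\|(\dot N_o,\dot N_e)\|_{Y_\mu},
\]
and \eqref{xizeta} gives the first claim. The second follows in the same way from $|M_n^{-1}|\le C/n$.
\end{proof}

\subsection{Truncation and the self-similar sheet}\label{sec:trunc}
The shifts in \eqref{NoNe} are unbounded in our norms. They all enter through multipliers $q(\delta\sD)$, where $q$ is one of the functions $\cosh x$, $\sinh x$, $m(x)$, $m(2x)$, $m_1(2x)$. Let $\Pi$ be the projection onto the frequencies $|n|\le\varepsilon/p$. We define $\N^\varepsilon$ by replacing each $q(\delta\sD)$ by $q(\delta\sD\Pi)$ in \eqref{NoNe} and in the definition of $G$. We do not alter \eqref{defh} or \eqref{deflambda}. At $p=0$ we have $\N^\varepsilon=\N$.

It is essential that the constant in the next lemma does not depend on $R$.

\begin{lemma}\label{nonlinear}
Let $r$ be small and $0<\varepsilon\le1$. Suppose that $\|f-f^\circ\|_{X_0}\le rR$, $p\le r$, $|\kappa-\kappa^\circ|\le r$, and $|W-sz|\le rR$ for $|z|\le10R$. Then $\N^\varepsilon$ is a smooth function of $(f,W,\kappa)$, and its derivative in $f$ satisfies
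\[
\|(d\N^\varepsilon(f)-L)g\|_{Y_\mu}\le CR(r+\varepsilon)\|g\|_{X_\mu}.
\]
\end{lemma}
\begin{proof}
Regard everything as a function of the normalized variable $(f-f^\circ)/R\in X_0$. We go through the ingredients of \eqref{NoNe}.

The scalars $h$ and $\lambda$ depend only on $p$ and on the $f_n,\partial_\tau f_n$ with $n\ge1$. They have bounded derivatives of the first two orders in the normalized variable and in $p$, because the weights $R^{|n|}$ dominate the factors $n^ke^{2n\delta}$.

The symbol of $q(\delta\sD\Pi)$ is $q(hpn)$ for $|pn|\le\varepsilon$, and $q(0)$ otherwise. It differs from $q(0)$ by at most $C\varepsilon$, and its derivatives in $h$ are at most $C\varepsilon$.

The function $\log Q$ has bounded derivatives by \eqref{Qbound}. The integral in \eqref{defH} is a bilinear expression whose $\|\cdot\|_1$ norm is at most $2\pi\|G\|_1\|\log Q\|$.

The $k$th Taylor coefficient of $W-sz$ is at most $rR(10R)^{-k}$, while $\|f\|_{1,0}\le5R$. So $R^{-1}(W\circ f-sf)$ and its first two derivatives are $O(r)$.

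Consequently $E/R$, $f'/R$, $G/R$, $H/R$ and $W\circ f/R$ are bounded in $\|\cdot\|_{1,0}$, together with their first two derivatives. Each term of \eqref{NoNe} is bilinear in these five functions, up to bounded scalars and multipliers. The terms of $N_e$ carry at most one additional $\sD$, and those of $N_o$ carry none. So $R^{-2}\N^\varepsilon$ has bounded second derivative with values in $Y_0$. Its first derivative changes by $O(r+\varepsilon)$ when we replace $(f,p,W,\kappa)$ by $(f^\circ,0,sz,\kappa^\circ)$. All the operations act pointwise in $\tau$, and the first derivative is linear in $g$. We may therefore place the weight $t^\mu$ on $g$.
\end{proof}

We now fix $r$ and $\varepsilon$, independently of $R$, so small that Lemmas~\ref{linear} and~\ref{nonlinear} give
\begin{equation}\label{contraction}
\|L^{-1}(d\N^\varepsilon(f)-L)\|_{X_\mu\to X_\mu}\le1/2 .
\end{equation}

We can already construct the configuration $\m$ of Theorem~\ref{main}. Take $p=0$ and $f$ independent of $\tau$, and use the norms of radius $2R$. Write the parameters as
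\[
(y_j,\Gamma_j,\beta)=(y_j^\circ,\Gamma_j^\circ,\beta^\circ)+\eta\,e,
\]
where $e$ lies in a fixed complement of the kernel of $d\mathcal P$. Define $W$ by \eqref{defW} with $V(y)=\sum\Gamma_j/(y-y_j)$, and let $\sigma$ be the image of $\sigma_f$ in the $y$-plane. We solve
\[
\N(f)=0,\qquad\eta^{-1}\Big(\mathcal P\big((y_j),(\Gamma_j),\beta\big)+\nu\eta^2\big(F_\sigma(y_j)\big)_j\Big)=0 .
\]
Both equations extend smoothly to $\eta=0$. There $W$ equals $sz$ plus a constant depending linearly on $e$, and the second equation is $d\mathcal P\,e=0$. So $(f,e)=(f^\circ,0)$ is a solution at $\eta=0$. The derivative there is block triangular, and it is invertible by Lemma~\ref{linear} and nondegeneracy.

The implicit function theorem gives a solution $(f^\infty,e)$ within $C_R\eta$ of $(f^\circ,0)$. By \eqref{BR}, the function $U\bar f'$ is then a real constant. It is also odd, so $U=0$. Thus \eqref{selfsim} holds on the sheet as well as at the $y_j$. This proves the first assertion of the theorem. From now on $\kappa$ and $c$ refer to $\m$, and $W^\infty$ denotes the corresponding function $W$.

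\subsection{An approximate patch}
\begin{lemma}\label{approx}
Let $W$ be continuous in $(z,\tau)$ and holomorphic in $z$, with $|W-W^\infty|\le t^{-\mu}$ for $|z|\le10R$. There is a function $f$, depending continuously on $W$, such that $\|f-f^\infty\|_{X_\mu}\le C_R$ and, for almost every $\tau$,
\begin{equation}\label{residual}
\sup_{\alpha\in\R}|N|\le C_R\,(e/R)^{\varepsilon/p}.
\end{equation}
\end{lemma}
\begin{proof}
We first check that $\|\N^\varepsilon(f^\infty)\|_{Y_\mu}\le C_R$. This quantity vanishes if $W=W^\infty$ and $p=0$. Changing $W$ contributes $C_Rt^{-\mu}$. Turning on $p$ changes $h$ and $\lambda$ by $O(p)$, and each symbol by $O(p|n|)$. The extra factor $|n|$ is harmless, since all the ingredients built from $f^\infty$ and $W^\infty$ are bounded at radius $2R$. Finally, $p\le t^{-\mu}$ when $t_0$ is large.

For $\eta$ small and $t_0$ large, the hypotheses of Lemma~\ref{nonlinear} hold at $f^\infty+g$ for all $g$ in a ball of radius $C_R$ in $X_\mu$. By \eqref{contraction}, the map
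\[
g\mapsto L^{-1}\big(Lg-\N^\varepsilon(f^\infty+g)\big)
\]
is a contraction of such a ball. Its fixed point depends continuously on $W$ and gives $f=f^\infty+g$ with $\N^\varepsilon(f)=0$.

It remains to compare the truncated and the true formulas for this $f$. The symbols differ only for $|n|>\varepsilon/p$, where both are bounded by $Ce^{2\delta|n|}$, and $\delta$ is small. First restore the multipliers that act directly on $\bar f'$ in $G$ and in the last term of $N_e$. In the norms of radius $e^{1/2}$, this changes $G$, $H$ and $\sD m_1(2\delta\sD)\bar f'$ by at most $C_R(e/R)^{\varepsilon/p}$. The true outer multipliers are bounded from these norms to the sup norm. Next, the difference between the true and truncated outer multipliers acts on functions that are bounded at radius $R$, so it obeys the same bound in the sup norm.

Hence $N$ is within $C_R(e/R)^{\varepsilon/p}$ of the truncated version of $N_o+\delta N_e$. The latter is constant in $\alpha$, and $N$ has mean zero. This gives \eqref{residual}.
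\end{proof}

Let $D^a(t)$ be the region $Z(\E_\delta)$ given by Lemma~\ref{approx}, viewed in the original variable $x$. Let $\omega^a=\varpi\mathbf 1_{D^a(t)}$ and $u^a=K*\omega^a$. We claim that
\begin{equation}\label{lipschitz}
\|\nabla u^a\|_{L^\infty}\le C_1|\varpi|,\qquad\|u^a\|_{L^\infty}\le Ct^{-1/2},
\end{equation}
with $C_1$ independent of $R$, $\eta$ and $\varpi$.

To see this, note that the nonconstant part of $f-f^\circ$ has norm at most $3r$ at radius $3$, and that $f_0$ does not appear in \eqref{defH}. So $\hat F\circ f$ and its derivative are bounded on the line $\im\alpha=-\delta$, by a constant independent of $R$. On this line $|f'|\ge\sinh\delta\ge p/2$. Therefore the tangential derivative of $4\pi p\hat F$ along $\partial D$ is bounded. The function $4\pi p\hat F$ is continuous, it is holomorphic outside $D$ and decays at infinity, and $4\pi p\hat F-\pi\bar z$ is holomorphic inside $D$. By the maximum principle, both $\hat F$ and $\nabla(4\pi p\hat F)$ are bounded on $\C$. Returning to the variable $x$ gives \eqref{lipschitz}.

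Put $\ell=(C_1+1)|\varpi|$. We now choose $R$ so that
\begin{equation}\label{chooseR}
4\pi\varepsilon(\log R-1)\ge20(C_1+1)|\nu| .
\end{equation}
Since $\varepsilon/p=4\pi\varepsilon|\varpi|t/|\nu|$, the right side of \eqref{residual} is then at most $C_Re^{-20\ell t}$.

\subsection{An exact patch}
\begin{lemma}\label{exact}
For $W$ as in Lemma~\ref{approx}, there is a patch $\omega_0(t)$, $t_0\le t\le T$, of vorticity $\varpi$ and circulation $\gamma$, which moves according to \eqref{local} and depends continuously on $W$. Its support lies within $e^{-\ell t}$ of $D^a(t)$, and $\|K*\omega_0\|_{L^\infty}\le C_*t^{-1/2}$. Moreover, for every Lipschitz function $\phi$,
\begin{equation}\label{weak}
\Big|\int\phi\,\tilde\omega_0(\tau)\,dy-\gamma\int\phi\,d\sigma\Big|\le C_R\eta^3t^{-\mu}\Lip(\phi).
\end{equation}
\end{lemma}
\begin{proof}
The approximate patch lies in $|z|\le3$. Cut off the stream function of $i\ol W$ between $|z|=4$ and $|z|=5$, and call the resulting field $w$. In the original variables, the external velocity is
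\[
v(x,t)=t^{\kappa-1}\big(\kappa y_0+\eta e^{i\varphi}w(z,\tau)\big).
\]
It is divergence free, and $|\nabla v|\le C/t$. Let $\omega_0$ be the solution of
\[
\partial_t\omega_0+(K*\omega_0+v)\cdot\nabla\omega_0=0,\qquad\omega_0(T)=\omega^a(T).
\]
It depends continuously on $W$.

The field $b=u^a+v$ has Lipschitz constant at most $\ell$. By \eqref{residual} and the bound $|f'|\ge p/2$, the normal velocity of $\partial D^a$ differs from that of $b$ by at most $C_*t^{1/2}e^{-20\ell t}$. So $\mathfrak r=\partial_t\omega^a+\dv(b\omega^a)$ is a measure on $\partial D^a$ with total mass zero and total variation at most $C_*te^{-20\ell t}$.

Let $\Phi=\log|\cdot|*(\omega_0-\omega^a)$. Then $\nabla\Phi\in L^2$ and $\|\nabla\Phi\|_{L^\infty}\le C_*$, and
\[
\partial_t(\omega_0-\omega^a)+\dv\big(b(\omega_0-\omega^a)\big)+\dv(\omega_0\nabla^\perp\Phi)=-\mathfrak r .
\]
We test this with $\Phi$, as in the usual $\dot H^{-1}$ stability estimate (see for instance \cite{Loeper}). The third term drops out, and we obtain
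\[
\frac d{dt}\|\nabla\Phi\|_{L^2}^2=2\int\nabla\Phi\cdot(\nabla b)\nabla\Phi\,dx+4\pi\int\Phi\,d\mathfrak r
\ge-2\ell\|\nabla\Phi\|_{L^2}^2-C_*t^{3/2}e^{-20\ell t}.
\]
Here we bounded the oscillation of $\Phi$ on $\partial D^a$ by $C_*\sqrt t$. Since $\Phi(T)=0$, integrating backward gives $\|\nabla\Phi\|_{L^2}^2\le C_*e^{-16\ell t}$. Hence
\[
\|\nabla\Phi\|_{L^\infty}\le C\|\nabla\Phi\|_{L^2}^{1/2}\|\Delta\Phi\|_{L^\infty}^{1/2}\le C_*e^{-4\ell t}.
\]
With \eqref{lipschitz}, this gives the bound on $K*\omega_0$.

Let $d(t)$ be the distance from a particle of $\omega_0$ to $D^a(t)$, so that $d(T)=0$. When $d>0$, the nearest point of $\partial D^a$ lies in the normal direction. So for almost every such $t$ we have $|d'|\le\ell d+C_*e^{-4\ell t}$. It follows that $d(t)\le C_*e^{-4\ell t}\le e^{-\ell t}$. In particular, the patch never meets the region where we cut off $W$.

The two patches have equal area, so their symmetric difference has area at most $C_*\sqrt t\,e^{-\ell t}$. It therefore suffices to prove \eqref{weak} for $\omega^a$. The normalized area measure of $Z(\E_\delta)$ is the image under $Z$ of a multiple of $|Z'|^2dA$ on $\E_\delta$. The map $Z$ is within $C_Rt^{-\mu}$ in $C^1$ of the map associated with $f^\infty$. The normalized area measure of $\E_\delta$ is within $O(\delta)$ of $\frac1{2\pi}\sqrt{4-w^2}\,dw$ when tested against Lipschitz functions. This gives an error $C_Rt^{-\mu}$ in the variable $z$, and multiplying by $|\gamma|\eta$ gives \eqref{weak}.
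\end{proof}

\section{Confinement of the small vortices}
The next lemma adapts the argument of \cite{Zbarsky} to a given external field. As there, energy forces most of the vorticity to stay concentrated, and the moments are renormalized to cancel the leading effect of the strain. Inequality \eqref{ISGineq} goes back to \cite{ISG}.

\begin{lemma}\label{cores}
Fix $1/4<\theta\le1/3$, $0<\mu<1/6$ and $A>0$. Let $\omega^{\rm in}\ne0$ be bounded, compactly supported and of one sign, with center of mass $0$, and let $t_0$ be sufficiently large. Suppose that $\omega(t_0)=\omega^{\rm in}$ and that $\omega$ is transported by $K*\omega+w$ on $[t_0,T]$. Here $w$ is bounded, Lipschitz and divergence free, and $\int w\omega=0$. Suppose also that on $B(0,t^\theta)$,
\[
w=\nabla^\perp\Psi+w_1,\qquad\Psi=\re\big(\varsigma(t)x^2\big),\qquad|\varsigma|+t|\varsigma'|\le A/t,\qquad|\nabla w_1|\le At^{-1-\mu}.
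\]
Then $\supp\omega(t)\subseteq B(0,t^\theta)$ for all $t\in[t_0,T]$.
\end{lemma}
\begin{proof}
In this proof constants may depend on the fixed data, but not on $t_0$ or $T$. After a reflection we may assume $\omega\ge0$. To lighten the notation we take $\int\omega=1$; for mass $\Gamma$, replace $K(x)$ by $\Gamma K(x)$ below, and $\Psi$ by $\Psi/\Gamma$ in the definition of $\Theta$.

We work on the maximal interval on which the conclusion holds. There $|\Psi|\le At^{-1/3}$ on the support. Write $u=K*\omega$ and $I_k=\int|x|^k\omega$. The center of mass stays at $0$, so $\int w_1\omega=0$, and therefore $|w_1(x)|\le At^{-1-\mu}(|x|+I_1)$.

\emph{Concentration.} Let $\psi=\log|\cdot|*\omega$. Then
\[
\frac d{dt}\int\Big(\frac\psi2+\Psi\Big)\omega=\int\big(\partial_t\Psi+w_1\cdot\nabla\Psi+w_1\cdot\nabla\psi\big)\omega=O(t^{-1-\mu}),
\]
where the last term is estimated after symmetrizing. Since $\omega$ is bounded, it follows that $\iint\log_+|x-y|\,\omega(x)\omega(y)\le C$. So for each $\epsilon\in(0,1/2)$ there is a ball $B(\tilde x,C_\epsilon)$ outside of which the mass is at most $\epsilon^2$. By Cauchy--Schwarz,
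\[
\int|y-\tilde x|\,\omega\le C_\epsilon+\epsilon\big(I_2^{1/2}+|\tilde x|\big).
\]
We also have $|\tilde x|\le\int|y-\tilde x|\,\omega$, because the center of mass is $0$. Hence
\begin{equation}\label{I1}
I_1\le4C_\epsilon+4\epsilon I_2^{1/2}.
\end{equation}

\emph{Moments.} Let $\Theta=|x|^2(1+2\Psi)$. This is chosen so that
\[
(K(x)+\nabla^\perp\Psi)\cdot\nabla\Theta=-4\Psi\,x^\perp\cdot\nabla\Psi=O(|x|^4/t^2).
\]
So along particle trajectories,
\begin{equation}\label{Theta}
\frac{d\Theta}{dt}=(u-K(x))\cdot\nabla\Theta+O\big(t^{-1-\mu}(|x|^2+I_2)\big).
\end{equation}
For an integer $k\ge1$, let $J_k=\int\Theta^k\omega$, which is comparable to $I_{2k}$. For any smooth $\phi$,
\begin{gather*}
\int(u-K(x))\cdot\nabla\phi\;\omega=\frac12\iint b_\phi(x,y)\,\omega(x)\omega(y),\\
b_\phi=(\nabla\phi(x)-\nabla\phi(y))\cdot K(x-y)-\nabla\phi(x)\cdot K(x)-\nabla\phi(y)\cdot K(y).
\end{gather*}
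We split $\Theta^k=|x|^{2k}+\chi$, where $|\nabla^j\chi|\le C|x|^{2k+2-j}/t$ for $j=1,2$. For $|y|\le|x|$ we have
\[
|b_\chi|\le C|x|^{2k-1}|y|/t .
\]
This follows from the mean value theorem when $|y|\ge|x|/2$, and from $|K(x-y)-K(x)|\le2|y|/|x|^2$ otherwise.

For $\phi=|x|^{2k}$ we have
\[
b_\phi=-2k\big(|x|^{2k-2}-|y|^{2k-2}\big)\frac{x\cdot y^\perp}{|x-y|^2},
\]
which vanishes if $k=1$. For $k\ge2$ we add $2k(|x|^{2k-4}-|y|^{2k-4})\,x\cdot y^\perp$, whose integral is zero. The sum is at most $C(|x|^{2k-4}|y|^2+|y|^{2k-4}|x|^2)$ in absolute value. To check this, expand $|x-y|^{-2}$ when $|y|\le|x|/2$, and use $|x\cdot y^\perp|\le|y||x-y|$ when $|x|$ and $|y|$ are comparable. Thus
\begin{equation}\label{ISGineq}
\Big|\iint b_{|x|^{2k}}\,\omega(x)\omega(y)\Big|\le CI_2I_{2k-4}.
\end{equation}
Combining these bounds with \eqref{Theta} and H\"older's inequality, we get
\[
J_1'\le\frac{CI_1^2}t+\frac{CJ_1}{t^{1+\mu}},\qquad
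J_k'\le CI_2J_k^{1-2/k}+\frac{CI_1}tJ_k^{1-1/(2k)}+\frac{CJ_k}{t^{1+\mu}}\quad(k\ge2).
\]
Fix $0<\epsilon_1<4\theta-1$. By \eqref{I1} with $\epsilon$ small, the first inequality gives $I_2\le Ct^{\epsilon_1}$. By Young's inequality, the second then gives
\[
(J_k^{2/k})'\le Ct^{\epsilon_1}+Ct^{-1-\mu}J_k^{2/k},\qquad\text{so}\qquad J_k\le Ct^{k(1+\epsilon_1)/2}.
\]
Taking $k$ large, we conclude that the mass outside $B(0,t^\theta/4)$ is at most $Ct^{-4}$.

\emph{Support.} Let $t^\theta/2\le|x|\le t^\theta$. We have
\[
u(x)-K(x)=\int\big[K(x-y)-K(x)+(y\cdot\nabla)K(x)\big]\omega(y)\,dy .
\]
The region $|y|\le t^\theta/4$ contributes at most $CI_2/|x|^3$. The rest contributes at most $Ct^{-2}$, since a bounded vorticity of mass $M$ induces a velocity at most $C\sqrt M$. So \eqref{Theta} gives
\[
\frac{d\Theta}{dt}\le Ct^{\epsilon_1-2\theta}+Ct^{2\theta-1-\mu}=o(t^{2\theta-1}).
\]
For $t_0$ large, no particle can cross the barrier $\Theta=t^{2\theta}/2$. The support then stays in $B(0,\frac34t^\theta)$, which closes the bootstrap.
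\end{proof}

\section{Coupling and passage to infinite time}\label{sec:coupling}
Let $\mathcal M$ be the linearization, at the given configuration, of the point vortex system in the variables $(y,\tau)$. We choose $\mu\in(0,1/6)$ so that $-\mu$ is not the real part of an eigenvalue of $\mathcal M$. Then $\partial_\tau-\mathcal M$ has a right inverse $\mathcal G$ on $[\tau_0,\tau_1]$ which is bounded in the norm $\sup t^\mu|\cdot|$, uniformly in the interval. It integrates forward on the spectral subspace with real parts below $-\mu$, and backward on the complementary one.

Set $y_0^\circ=y_0$, and fix $\rho$ so that the discs $B(y_j^\circ,3\rho)$, $0\le j\le n_0$, are disjoint. We take $\eta\le\rho/(20R)$. Let $V_j^\infty$ be the Cauchy transform of $\m$ with its $j$th component removed, where component $0$ is the sheet.

Consider tuples $(V_0,\dots,V_{n_0},Y_1,\dots,Y_{n_0})$, where $V_j$ is continuous on $\ol B(y_j^\circ,\rho)\times[\tau_0,\tau_1]$ and holomorphic in $y$, and $Y_j$ is a $1$-Lipschitz path. Let $\mathcal K$ be the set of tuples with
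\begin{equation}\label{K}
|V_0-V_0^\infty|\le\eta t^{-\mu},\qquad|V_j-V_j^\infty|\le t^{-\mu},\qquad|Y_j-y_j|\le\eta^{3/2}t^{-\mu}\qquad(j\ge1).
\end{equation}
This is a closed convex set in the uniform norm. We will define a map from $\mathcal K$ to itself whose fixed points are Euler solutions.

Take an element of $\mathcal K$. The function $W$ obtained from $V_0$ by \eqref{defW} satisfies the hypothesis of Lemma~\ref{exact}, which gives a patch $\omega_0$.

For $j\ge1$, cut off the stream function of $i\ol{V_j}$ between the radii $\rho/2$ and $3\rho/4$, and let $v_j(x,t)$ be the corresponding velocity in the original variables. Put $x_j(t)=t^\kappa Y_j(\tau)$. Translate $\omega_j^{\rm in}$ so that its center of mass is $0$. With this datum at time $t_0$, solve the Euler equation with the external field
\[
w(x,t)=v_j(x_j(t)+x,t)-\langle v_j\rangle(t),
\]
where $\langle v_j\rangle$ is the average of the first term against the solution. On $B(0,t^\theta)$, Cauchy's estimates and \eqref{K} show that $w$ has the form required in Lemma~\ref{cores}, with
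\[
\varsigma(t)=\tfrac12t^{-2\kappa}(V_j^\infty)'(y_j),\qquad|\nabla w_1|\le Ct^{-1}\big(t^{-\mu}+t^{\theta-1/2}\big)\le Ct^{-1-\mu}.
\]
Translating the solution by $x_j(t)$, we obtain a vorticity $\omega_j(t)$ with center of mass $x_j(t)$, supported in $B(x_j(t),t^\theta)$.

Now let $\hat V_j$ be the Cauchy transform of $\sum_{k\ne j}\tilde\omega_k$, for $0\le j\le n_0$. For $j\ge1$, let
\[
\mathcal R_j=\frac1{\Gamma_j}\int i\,\ol{\hat V_j}\;\tilde\omega_j\,dy-\kappa Y_j .
\]
With $Y=(Y_j)$ and $\mathbf y=(y_j)$, define
\[
\hat Y=\mathbf y+\mathcal G\big(\mathcal R-\mathcal M(Y-\mathbf y)\big).
\]
We check that $(\hat V,\hat Y)\in\mathcal K$. Replacing $\tilde\omega_k$ by $\Gamma_k\delta_{Y_k}$ for $k\ge1$ changes $\hat V_j$ and $\mathcal R_j$ by $O(t^{\theta-1/2})$. By \eqref{weak}, replacing $\tilde\omega_0$ by $\gamma\sigma$ changes them by at most $C_R\eta^3t^{-\mu}$. Hence
\[
|\hat V_j-V_j^\infty|\le\big(C\eta^{3/2}+C_R\eta^3\big)t^{-\mu}+Ct^{\theta-1/2}.
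\]
After these replacements, $\mathcal R$ is a smooth function of $Y$. It vanishes at $\mathbf y$ by \eqref{selfsim}, and its derivative there is within $C_R\eta^2$ of $\mathcal M$. Hence
\[
|\mathcal R-\mathcal M(Y-\mathbf y)|\le C_R\eta^3t^{-\mu}+Ct^{\theta-1/2}.
\]
Since $\theta-1/2\le-1/6<-\mu$, the bounds \eqref{K} and the Lipschitz bound hold for $(\hat V,\hat Y)$, if $\eta$ is small and then $t_0$ is large.

The map $(V,Y)\mapsto(\hat V,\hat Y)$ is continuous, by Lemma~\ref{exact} and Yudovich's theorem. The functions $\hat V_j$ are uniformly bounded and holomorphic on $B(y_j^\circ,2\rho)$. They are uniformly Lipschitz in $\tau$ on $[\tau_0,\tau_1]$, since all particle velocities are bounded. So the image is precompact, and Schauder's theorem gives a fixed point.

At the fixed point, each $V_j$ is the true field of the other components. Moreover $\partial_\tau Y=\mathcal R$, which says that $x_j'=\langle v_j\rangle$. So every $\omega_j$ is transported by the total velocity, and $\omega^T=\sum_{j\ge0}\omega_j$ solves \eqref{euler} on $[t_0,T]$.

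This solution satisfies parts 1--4 of Theorem~\ref{main} on $[t_0,T]$, with constants independent of $T$. Part 1 follows from \eqref{K} and Lemma~\ref{cores}. Part 3 is in Lemma~\ref{exact}, and part 4 follows from part 1 and \eqref{weak}. For part 2, note that $Z(\E_\delta)$ is within $C\delta$ of the arc $Z([-2,2])$, and that $\delta\sqrt t\le C_*t^{-1/2}$.

Finally, we let $T\to\infty$. Along a subsequence, the points $x_j(t_0)$ converge and $\omega_0(t_0)$ converges weak-$*$. The flows then converge on bounded time intervals, and each component converges weak-$*$ at each time. The limit is a solution on $[t_0,\infty)$, and the estimates pass to it. For each fixed $t$, the maps $Z$ and the numbers $\delta$ converge along a further subsequence. So $\supp\omega_0(t)$ lies within $e^{-\ell t}$ of a region of the same form as $D^a(t)$, with area $\gamma/\varpi$ and perimeter $O(\sqrt t)$.

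It remains to see that the limit $\omega_0$ is still a patch. The area of its support is constant in time, and we have just shown that it is at most $\gamma/\varpi+C_*\sqrt t\,e^{-\ell t}$. So it is at most $\gamma/\varpi$. On the other hand, $0\le\omega_0/\varpi\le1$ and $\int\omega_0=\gamma$. Hence $\omega_0$ equals $\varpi$ almost everywhere on its support. This completes the proof of Theorem~\ref{main}.\qed

\appendix
\section{Proof of Lemma~\ref{configlemma}}
For part 1, multiply \eqref{selfsim} by $y$, integrate against $\m$, and symmetrize the principal value integral. This gives
\[
\frac12\Big(\int d\m\Big)^2-\frac12\sum_j\Gamma_j^2=c\int|y|^2d\m .
\]
The left side is real and $\im c\ne0$, so both sides vanish.

Suppose there are no point vortices. Then $\int d\m=0$. On the arcs, the boundary values of $F=F_\m$ are $F_\pm=c\bar y\pm J/2$, where $J\,dy=-2\pi i\,d\m$. At the ends of the arcs $J$ vanishes, and $F'$ has at most an inverse square root singularity. By Stokes' theorem and an integration by parts along the arcs,
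\[
\int_{\C\setminus\supp\m}|F'|^2dA=\frac1{2i}\int\big(\bar F_+dF_+-\bar F_-dF_-\big)=\im\int c\,\bar J\,d\bar y=2\pi\beta\int d\m=0 .
\]
So $F=0$ and $\m=0$.

For part 2, recall that $i\ol{\mathcal P_j}$ is the velocity of the $j$th vortex in the variables $(y,\tau)$. Two vortices do not change their own mutual distance. So for $\{j,k,l\}=\{1,2,3\}$,
\[
\frac d{d\tau}|y_j-y_k|^2=\Gamma_l\,q_l-|y_j-y_k|^2,
\]
where $q_l$ depends only on the positions and vanishes when the points are collinear. In an expanding configuration the left side is zero. Hence every $q_l$ is nonzero, and the points form a proper triangle. By varying the three circulations, we can change the three rates independently. These rates determine the three velocities up to an infinitesimal rigid motion. Varying $\beta$ produces the rotation, and translating all three points by $b$ produces the uniform velocity $-\kappa b$. So $d\mathcal P$ is onto.

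For part 3, divide the circulations by $-3/\sqrt2$ and keep the untranslated coordinate. Let
\[
F(z)=\frac2{z+1}+\frac2{z-1}-\frac1{z-1-i\sqrt2},\qquad c_0=\frac{5-i\sqrt2}6,\qquad P(z)=F(z)-c_0\bar z-\frac{1-2\sqrt2\,i}6 .
\]
The center of vorticity is $z_c=-(1+i\sqrt2)/3$, and $P(z)=F(z)-c_0\ol{(z-z_c)}$. Direct substitution shows that $P$ vanishes at each of the three vortices when its own term is omitted. Since $-3c_0/\sqrt2$ has imaginary part $1/2$, the configuration is expanding.

We have $P(0)=1/6$ and $|c_0|<1$. For $|z|\le1/10$,
\[
|F'(z)+4|\le\frac{4|3z^2-z^4|}{|1-z^2|^2}+\frac1{(\sqrt3-1/10)^2}\le\frac12 .
\]
So $z\mapsto z+P(z)/4$ has Lipschitz constant at most $3/8$ on this disc, and it maps the disc into itself. At its fixed point, $P=0$ and $|F'|\ge7/2>|c_0|$. This point is a saddle.\qed

\begin{thebibliography}{99}

\bibitem{BP}
D.~Benedetto and M.~Pulvirenti.
From vortex layers to vortex sheets.
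\emph{SIAM J. Appl. Math.}, 52:1041--1056, 1992.

\bibitem{CLS}
R.~E. Caflisch, M.~C. Lombardo, and M.~Sammartino.
Vortex layers of small thickness.
\emph{Comm. Pure Appl. Math.}, 73:2104--2179, 2020.

\bibitem{CFW}
D.~Cao, J.~Fan, and G.~Wang.
An improved bound on the support diameter of nonnegative planar Euler vorticity.
Preprint, arXiv:2609.16869, 2026.

\bibitem{DDMP}
J.~D\'avila, M.~del Pino, M.~Musso, and S.~Parmeshwar.
An expanding self-similar vortex configuration for the 2D Euler equations.
Preprint, arXiv:2410.18220, 2024.

\bibitem{Dritschel}
D.~G. Dritschel.
The stability of elliptical vortices in an external straining flow.
\emph{J. Fluid Mech.}, 210:223--261, 1990.

\bibitem{DE}
T.~D. Drivas and T.~M. Elgindi.
Singularity formation in the incompressible Euler equation in finite and infinite time.
\emph{EMS Surv. Math. Sci.}, 10:1--100, 2023.

\bibitem{DR}
J.~Duchon and R.~Robert.
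Global vortex sheet solutions of Euler equations in the plane.
\emph{J. Differential Equations}, 73:215--224, 1988.

\bibitem{EFM}
A.~Enciso, A.~J. Fern\'andez, and D.~Meyer.
Desingularization of vortex sheets for the 2D Euler equations.
Preprint, arXiv:2505.18655, 2025.

\bibitem{ILL}
D.~Iftimie, M.~C. Lopes~Filho, and H.~J. Nussenzveig~Lopes.
On the large-time behavior of two-dimensional vortex dynamics.
\emph{Phys. D}, 179:153--160, 2003.

\bibitem{IM}
D.~Iftimie and C.~Marchioro.
Self-similar point vortices and confinement of vorticity.
\emph{Comm. Partial Differential Equations}, 43:347--363, 2018.

\bibitem{ISG}
D.~Iftimie, T.~C. Sideris, and P.~Gamblin.
On the evolution of compactly supported planar vorticity.
\emph{Comm. Partial Differential Equations}, 24:1709--1730, 1999.

\bibitem{IJ}
A.~D. Ionescu and H.~Jia.
Axi-symmetrization near point vortex solutions for the 2D Euler equation.
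\emph{Comm. Pure Appl. Math.}, 75:818--891, 2022.

\bibitem{Kida}
S.~Kida.
Motion of an elliptic vortex in a uniform shear flow.
\emph{J. Phys. Soc. Japan}, 50:3517--3520, 1981.

\bibitem{Loeper}
G.~Loeper.
Uniqueness of the solution to the Vlasov--Poisson system with bounded density.
\emph{J. Math. Pures Appl.}, 86:68--79, 2006.

\bibitem{Love}
A.~E.~H. Love.
On the stability of certain vortex motions.
\emph{Proc. London Math. Soc.}, 25:18--42, 1893.

\bibitem{Marchioro}
C.~Marchioro.
Bounds on the growth of the support of a vortex patch.
\emph{Comm. Math. Phys.}, 164:507--524, 1994.

\bibitem{MP}
C.~Marchioro and M.~Pulvirenti.
\emph{Mathematical theory of incompressible nonviscous fluids}.
Springer, New York, 1994.

\bibitem{ONeil}
K.~A. O'Neil.
Collapse and concentration of vortex sheets in two-dimensional flow.
\emph{Theor. Comput. Fluid Dyn.}, 24:39--44, 2010.

\bibitem{SSBF}
C.~Sulem, P.-L. Sulem, C.~Bardos, and U.~Frisch.
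Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability.
\emph{Comm. Math. Phys.}, 80:485--516, 1981.

\bibitem{Yudovich}
V.~I. Yudovich.
Non-stationary flows of an ideal incompressible fluid.
\emph{\v{Z}. Vy\v{c}isl. Mat. i Mat. Fiz.}, 3:1032--1066, 1963.

\bibitem{Zbarsky}
S.~Zbarsky.
From point vortices to vortex patches in self-similar expanding configurations.
\emph{Comm. Math. Phys.}, 388:707--733, 2021. arXiv:1912.10862.

\end{thebibliography}
\end{document}
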